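\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Regularity for the $k$-Hessian equation]
{$C^{1,\alpha}$ and $W^{2,1+\varepsilon}$ regularity for the $k$-Hessian equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider admissible solutions of $\sigma_k(D^2u)=f$ for all $2\le k\le n$, assuming only that $0<\lambda\le f\le\Lambda$.
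We prove interior $C^{1,\alpha}$ and $W^{2,1+\varepsilon}$ estimates of Pogorelov type with $\alpha=\sqrt{\lambda/\Lambda}$ and $\varepsilon=c(n)\alpha$.
We also prove global estimates, with smaller explicit exponents, for strictly $(k-1)$-convex $C^{2,\beta}$ domains and $C^{2,\beta}$ boundary values.
For $k=2$ the estimates are purely interior, and the Hessian lies in weak $L^{p}$ for $p=(1+\alpha)/(1-\alpha)$, which is optimal in every dimension.
For every $k$, the order of $\varepsilon$ as $\lambda/\Lambda\to0$ is optimal, and $\alpha$ is within a factor $\sqrt2$ of the best dimension-free exponent.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns gradient H\"older estimates and Hessian integrability for the $k$-Hessian equation
\begin{equation}\label{eq}
\sigma_k(D^2u)=f\quad\text{in }\Omega,\qquad 0<\lambda\le f\le\Lambda .
\end{equation}
Here $\Omega\subset\mathbb R^n$ is a bounded domain, $2\le k\le n$, and $\sigma_k(A)$ is the $k$-th elementary symmetric function of the eigenvalues of a symmetric matrix $A$.
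The G{\aa}rding cone is
\[
\Gamma_k:=\{A:\ \sigma_1(A)>0,\dots,\sigma_k(A)>0\}.
\]
A $C^2$ function is $k$-admissible if its Hessian takes values in $\Gamma_k$.
A continuous function is $k$-convex if every $C^2$ function touching it from above has Hessian in $\overline\Gamma_k$ at the contact point.
A weak solution of \eqref{eq} is a continuous $k$-convex function whose Hessian measure \cite{TW1,TW2} is $f\,dx$.
We take $\lambda<\Lambda$ and put
\[
\alpha_*:=\sqrt{\frac\lambda\Lambda},\qquad
p_*:=\frac{1+\alpha_*}{1-\alpha_*}=\frac{\sqrt\Lambda+\sqrt\lambda}{\sqrt\Lambda-\sqrt\lambda}.
\]

When $k=n$, strictly convex solutions belong to $C^{1,\alpha}_{\rm loc}$ by Caffarelli \cite{Caff}.
The planar case goes back to Heinz \cite{Heinz}, and Forzani-Maldonado \cite{FM} gave an explicit exponent depending on $n$.
These solutions also belong to $W^{2,1+\varepsilon}_{\rm loc}$, by De Philippis-Figalli-Savin \cite{DFS} and Schmidt \cite{Schmidt}, following De Philippis-Figalli \cite{DF}.
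When $k=2$, Lyu \cite{Lyu2} and, independently, He \cite{He} proved both interior estimates for admissible solutions, with unspecified exponents depending on $n,\lambda,\Lambda$.

Less is known for $3\le k\le n-1$.
Chen-Wang-Wu \cite{CWW} obtained $C^{1,\alpha}$ estimates for convex solutions vanishing on the boundary.
General solutions are locally Lipschitz, by He \cite{He} and Liu-Ma-Zang \cite{LMZ}, and lie in $W^{2,1}_{\rm loc}$, by Lyu \cite{LyuK}.
The $W^{2,p}$ estimates of \cite{LyuK,LyuKG} require a continuous density.
For $k\ge3$ there are weak solutions which are not $C^1$ (see \cite{He}), and weak solutions which lie in no $W^{2,p}_{\rm loc}$ with $p>1$ (see \cite{Mooney,LyuK}).
Some substitute for strict convexity is therefore necessary.
We use the one in the Pogorelov estimate of Chou-Wang \cite{CW}.

Our first theorem covers every $k$, with a H\"older exponent independent of $n$ and $k$.
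Throughout, $c_n\in(0,1/n]$ is a constant depending only on $n$.

\begin{theorem}\label{thm1}
Let $u\in C^4(\Omega)$ be a bounded $k$-admissible solution of \eqref{eq}.
Let $\Omega'\Subset\Omega$ be open, and let $w\in C(\overline{\Omega'})$ be $k$-convex with $w\le u$ on $\partial\Omega'$.
For $\delta>0$ put $U:=\{x\in\Omega':w-u>\delta\}$.
Then
\[
\|u\|_{C^{1,\alpha_*}(U)}+\|u\|_{W^{2,1+\varepsilon}(U)}\le C,\qquad \varepsilon:=c_n\alpha_*,
\]
where $C$ depends only on $n,\lambda,\Lambda,\delta,\diam\Omega,\dist(\Omega',\partial\Omega)$, and $\|u\|_{L^\infty(\Omega)}$.
\end{theorem}

For $n=k=2$, Lu-Yan-Yu-Zhou \cite{LYYZ} proved that the Hessian lies locally in weak $L^{p_*}$, and that this is sharp.
Their proof uses the partial Legendre transform.
We obtain the same exponent for the $2$-Hessian equation in all dimensions.

\begin{theorem}\label{thm2}
Let $k=2$, and let $u\in C^4(B_2)$ be a bounded $2$-admissible solution of \eqref{eq} in $B_2$.
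Then
\[
\|u\|_{C^{1,\alpha_*}(B_1)}+\sup_{P>0}P^{p_*}\bigl|\{x\in B_1:|D^2u|>P\}\bigr|\le C,
\]
where $C$ depends only on $n,\lambda,\Lambda$, and $\|u\|_{L^\infty(B_2)}$.
In particular, $u$ is bounded in $W^{2,p}(B_1)$ for every $p<p_*$.
\end{theorem}

In \cite{Lyu2} a $W^{2,1+\varepsilon}$ bound is converted into a $C^{1,\alpha}$ bound with $\alpha=\varepsilon/(n+\varepsilon)$.
That implication needs no positive lower bound on $f$, and it is not contained in our results.
For \eqref{eq}, however, even $\varepsilon=p_*-1$ would give only $2\alpha_*/(n-(n-2)\alpha_*)$.
This is less than $\alpha_*$ for $n\ge3$ and tends to zero as $n\to\infty$.

A $C^2$ boundary is strictly $(k-1)$-convex if its second fundamental form, taken positive on spheres, lies in $\Gamma_{k-1}$ at every point.
With $C^{2,\beta}$ data, global $C^{1,\alpha}$ estimates are due to Savin-Zhang \cite{SZ} for $k=n$ and to Wu \cite{Wu} for convex solutions.
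For $k=2$, Lyu \cite{Lyu2} proved a global $W^{2,1+\varepsilon}$ estimate and a global $C^{1,\alpha}$ estimate with
$\alpha=\min\{\varepsilon/(n+\varepsilon),\beta/2,1/(12n+1)\}$.

\begin{theorem}\label{thm3}
Let $0<\beta<1$, let $\partial\Omega\in C^{2,\beta}$ be strictly $(k-1)$-convex, and let $\varphi\in C^{2,\beta}(\partial\Omega)$.
If $u\in C^4(\overline\Omega)$ is a $k$-admissible solution of \eqref{eq} with $u=\varphi$ on $\partial\Omega$, then
\[
\|u\|_{C^{1,\alpha}(\overline\Omega)}+\|u\|_{W^{2,1+\varepsilon}(\Omega)}\le C,\qquad
\alpha:=\min\Bigl\{\alpha_*,\frac\beta2,\frac1{2k+2}\Bigr\},\quad \varepsilon:=c_n\alpha^2,
\]
where $C$ depends only on $n,\lambda,\Lambda,\beta,\Omega$, and $\|\varphi\|_{C^{2,\beta}(\partial\Omega)}$.
\end{theorem}

A function $w$ as in Theorem~\ref{thm1} exists near almost every point, and this gives a statement with no additional hypothesis.

\begin{corollary}\label{cor}
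Every weak solution of \eqref{eq} belongs to $C^{1,\alpha_*}_{\rm loc}\cap W^{2,1+c_n\alpha_*}_{\rm loc}$ outside a relatively closed null set.
If $k=2$, this set is empty and $D^2u$ lies locally in weak $L^{p_*}$.
\end{corollary}

The following examples limit any further improvement of the interior exponents.

\begin{proposition}\label{ex}
In each of the following cases there are a ball $\Omega$, a weak solution $u$ of \eqref{eq}, and $\Omega',w,U$ as in Theorem~\ref{thm1} with the stated property.

\textup{(i)} For all $2\le k\le n$ and $\lambda<\Lambda$: $u\notin W^{2,p_*}(U)$.

\textup{(ii)} For $k\ge2$, $\Lambda>2\lambda$, and all sufficiently large $n$: $u\notin C^{1,\sqrt2\alpha_*}(U)$.
\end{proposition}

Part (i) is a direct consequence of the example in \cite{LYYZ}.
We do not determine the exact H\"older exponent, or the exact Sobolev exponent for $k\ge3$.
Nor do we know whether the entry $1/(2k+2)$ in Theorem~\ref{thm3} is needed.

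We prove the H\"older estimate first and deduce the Sobolev estimates from it, reversing the order in \cite{He,Lyu2}.
The test function is a weighted form of the three-point function of Hung-Liu-Trudinger \cite{HLT}, who proved Hessian bounds for $k=2$ and $k=n$ with Dini densities.
Optimizing over all displacements along the segment gains a factor $\alpha^{-2}$ in $\sigma_k$, which compensates for the ratio $\Lambda/\lambda$.
The weight introduces a shear, which does not preserve $\sigma_k$.
We control it by a matrix Riccati equation.

Section~2 establishes the interior H\"older estimate.
Section~3 completes the proofs of Theorems~\ref{thm1} and~\ref{thm2}, and Section~4 proves Theorem~\ref{thm3}.
Corollary~\ref{cor} and Proposition~\ref{ex} are proved in the appendix.

\section{Interior \texorpdfstring{$C^{1,\alpha}$}{C1,alpha} estimates}

Write $A[\xi]:=A\xi\cdot\xi$, $A:B:=\tr(AB)$, and $T(A):=(\partial\sigma_k/\partial A_{ij})$.
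For every symmetric $A$ and unit vector $e$,
\begin{equation}\label{rankone}
\sigma_k(A+te\otimes e)=\sigma_k(A)+tT(A)[e],\qquad T(A)[e]=\sigma_{k-1}(A|_{e^\perp}),
\end{equation}
and $\tr T(A)=(n-k+1)\sigma_{k-1}(A)$.
We use the following standard facts \cite{CNS,WangS}.
The cone $\Gamma_k$ is open and convex, it contains the positive definite matrices, and $\sigma_k=0$ on its boundary.
The functions $\sigma_k^{1/k}$ and $(\sigma_k/\sigma_1)^{1/(k-1)}$ are concave on $\Gamma_k$.
By homogeneity they are superadditive, so they do not decrease when an element of $\overline\Gamma_k$ is added.
If $A\in\Gamma_k$, then $T(A)>0$, $A|_{e^\perp}\in\Gamma_{k-1}$, and $|A|\le\tr A$.

\subsection{Matrix inequalities}

In this subsection $e$ is a unit vector and $\xi_e:=e\cdot\xi$.

\begin{lemma}\label{lemT}
Let $B\in\Gamma_k$ have eigenvalues $b_i$, and let $T_i$ be the corresponding eigenvalues of $T:=T(B)$.

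\textup{(i)} If $s>0$ and $\sigma_k(B)\ge s^k$, then $T_i\ge s^k/(b_i^++s)$.

\textup{(ii)} If $0<\eta\le1$ and $q\in\mathbb R^n$ satisfies $|q|\le\eta^2/(49k)$, then
\[
2|q\cdot TBe|\le\eta\bigl(T[e]+T[Be]+T[q]\bigr).
\]
\end{lemma}

\begin{proof}
Let $b'$ be the eigenvalue vector with $b_i$ removed.
Then $\sigma_k(b')\le T_i^{k/(k-1)}$: this is trivial if $\sigma_k(b')\le0$, and otherwise follows from Maclaurin's inequality.
Hence
\[
s^k\le b_iT_i+\sigma_k(b')\le T_i\bigl(b_i^++T_i^{1/(k-1)}\bigr).
\]
This proves (i) if $T_i\le s^{k-1}$, and the other case is immediate.

For (ii) we first show that
\begin{equation}\label{TiTj}
|b_i|\sqrt{T_i}\le2\sqrt k\,(|b_i|+|b_j|)\sqrt{T_j}\quad\text{for all }i,j.
\end{equation}
We may assume $T_i>T_j$.
Let $S_l$ be the $l$-th symmetric function of the eigenvalues other than $b_i,b_j$, so that $T_i=b_jS_{k-2}+S_{k-1}$ and $S_{k-2}>0$.
Newton's inequality $S_{k-2}S_k\le\frac{k-1}kS_{k-1}^2$ gives
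\[
T_iT_j=S_{k-2}\,\sigma_k(B)+S_{k-1}^2-S_{k-2}S_k\ge S_{k-1}^2/k.
\]
Since $b_iT_i-b_jT_j=(b_i-b_j)S_{k-1}$, we get $|b_i|T_i\le|b_j|T_j+|b_i-b_j|\sqrt{kT_iT_j}$.
Division by $\sqrt{T_i}$ yields \eqref{TiTj}.

Work in an eigenbasis of $B$, and put $r:=\eta/(7\sqrt k)$ and $E:=T[e]+T[Be]$.
If $|b_i|\ge r$, then \eqref{TiTj} gives $T_i\le8kr^{-2}(1+b_j^2)T_j$ for all $j$.
Averaging with the weights $e_j^2$ gives $T_i\le8kr^{-2}E$.
We split the sum according to whether $|b_i|<r$, and obtain
\[
2\sum_iT_i|b_ie_iq_i|\le r\bigl(T[e]+T[q]\bigr)+2\sqrt{8k}\,r^{-1}|q|E .
\]
As $|q|\le r^2$, this proves (ii).
\end{proof}

The next lemma estimates the cost of a small shear in the direction $e$.

\begin{lemma}\label{shear}
Let $B\in\Gamma_k$, $B[e]\le1$, $0<t\le1$, $0<\eta\le1/10$, and $|q|\le\eta^2/(49k)$.
There is $\widetilde B\in\Gamma_k$ with $\sigma_k(\widetilde B)\ge\sigma_k(B)$ such that, for each $\xi\in\mathbb R^n$, some $p\in\mathbb R$ satisfies
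\[
\widetilde B[\xi]\le B[\xi+t(q\cdot\xi+p)e]-\frac{tp^2}{16\eta}+35\eta t\bigl(\xi_e^2+(q\cdot\xi)^2\bigr).
\]
\end{lemma}

\begin{proof}
Solve
\[
\frac{d}{ds}B_s=q\otimes B_se+B_se\otimes q+\eta\,(e\otimes e+B_se\otimes B_se+q\otimes q),\qquad B_0=B.
\]
The function $y:=B_s[e]$ satisfies $y'=2q_ey+\eta(1+y^2+q_e^2)$, so $0\le y'\le3\eta(1+y^2)$.
Thus $y\ge y(0)$ and $\arctan y\le\pi/4+3/10$ for $s\le1$.
Given $y$, the equation for $B_se$ is linear.
Hence the solution exists on $[0,1]$.
By Lemma~\ref{lemT}(ii), $\sigma_k(B_s)$ is nondecreasing as long as $B_s\in\Gamma_k$, so $B_s$ never leaves $\Gamma_k$.
Put $\widetilde B:=B_t$.

Fix $\xi$ and let $\ell:=q\cdot\xi$.
Define $\zeta(s):=\xi+m(s)e$ by the linear equation
\[
m'=-q\cdot\zeta-\omega,\qquad\omega:=\eta B_se\cdot\zeta,\qquad m(t)=0 .
\]
Then
\begin{equation}\label{char}
\frac d{ds}B_s[\zeta]=\eta\bigl(\zeta_e^2+(q\cdot\zeta)^2\bigr)-\frac{\omega^2}\eta .
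\end{equation}
Put $N:=\int_0^t\omega^2\,ds$ and define $p$ by $m(0)=t(\ell+p)$.
From $m(s)=(t-s)\ell+\int_s^t(q_em+\omega)$ and $|q|\le\eta$ we get
\[
\max_{[0,t]}|m|\le2\bigl(t|\ell|+\sqrt{tN}\bigr),\qquad t|p|\le2\eta t|\ell|+2\sqrt{tN}.
\]
The first bound gives $\zeta_e^2+(q\cdot\zeta)^2\le2\xi_e^2+34\ell^2+32N$.
The second gives $N\ge tp^2/8-\eta^2t\ell^2$.
Integrating \eqref{char} and using $32\eta\le1/(2\eta)$ finishes the proof.
\end{proof}

In the next two statements, $a$ belongs to a fixed compact interval $J\subset(0,1)$.
The constants $C$ and $\delta_0$ depend only on $k$ and $J$, and $0<\delta\le\delta_0$.

\begin{lemma}\label{gain}
Let $B\in\Gamma_k$ with $\sigma_k(B)\ge s^k$, where $0<s\le\delta$, and let $|\nu-\frac{1+a}2e|\le\delta$.
Suppose that a symmetric matrix $A$ satisfies
\[
B[\xi+\tau e]\le A[\xi]+(a+\delta)\tau^2+2\tau\,\nu\cdot\xi\quad\text{for all }\xi\in\mathbb R^n,\ \tau\in\mathbb R.
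\]
Then $A\in\Gamma_k$ and $\sigma_k(A)\ge(a^{-2}-C\delta)s^k$.
\end{lemma}

\begin{proof}
Taking $\xi=0$ shows that $D:=a+2\delta-B[e]>0$.
Put $v:=Be-\nu$.
Optimizing in $\tau$ gives $A\ge B+v\otimes v/D$.
Thus $A\in\Gamma_k$.
By \eqref{rankone} and Lemma~\ref{lemT}(i), in an eigenbasis of $B$,
\begin{equation}\label{gain1}
\sigma_k(A)\ge s^k\Bigl(1+\frac1D\sum_i\frac{v_i^2}{b_i^++\delta}\Bigr).
\end{equation}
Let $0<c\le a^{-1}-1$ and $\gamma:=c^2+2c$.
Put $c_i:=c$ if $b_i\ge0$ and $c_i:=\gamma/2$ otherwise.
In both cases $c_i(1+a-2b_i)-c_i^2b_i^+\ge c(1+a)-\gamma b_i$.
Therefore
\begin{align*}
\sum_i\frac{v_i^2}{b_i^++\delta}
&\ge\sum_i\bigl(-2c_iv_ie_i-c_i^2(b_i^++\delta)e_i^2\bigr)\\
&\ge c(1+a)-\gamma B[e]-C\delta
\ \ge\ \gamma D+c(1-a-ca)-C_0\delta,
\end{align*}
where $C_0$ depends only on $J$.
Choose $c:=a^{-1}-1-C_1\delta$, with $C_1$ large and then $\delta_0$ small, so that $c(1-a-ca)=caC_1\delta\ge C_0\delta$.
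Then \eqref{gain1} gives $\sigma_k(A)\ge(1+\gamma)s^k=(a^{-1}-C_1\delta)^2s^k$.
\end{proof}

\begin{proposition}\label{matrix}
Let $0<\theta<1$, $\theta':=1-\theta$, $0<s\le\delta$, and $|q|\le\delta^2$.
Put $2\nu:=(1+a)e+(1-2\theta)q$.
Let $B_1,B_2\in\Gamma_k$ satisfy $\sigma_k(B_i)\ge s^k$, and let $A$ be symmetric.
Suppose that for all $\xi\in\mathbb R^n$ and $\tau,\kappa\in\mathbb R$, with $\ell:=q\cdot\xi$,
\begin{multline}\label{H}
\theta B_1[\xi+(\tau+\theta'\kappa)e]+\theta'B_2[\xi+(\tau-\theta\kappa)e]\\
\le A[\xi]+a\tau^2+2\tau\,\nu\cdot\xi+\theta\theta'\bigl(a\kappa^2-(1+a)\kappa\ell+\tfrac34\ell^2\bigr).
\end{multline}
Then $A\in\Gamma_k$ and $\sigma_k(A)\ge(a^{-2}-C\delta)s^k$.
\end{proposition}

\begin{proof}
Taking $\xi=0$, $\kappa=1$, and $\tau=\theta$ or $\tau=-\theta'$ gives $B_i[e]\le a$.
Apply Lemma~\ref{shear} with $\eta:=7\sqrt k\,\delta$, once to $B_1$ and $q$ with $t=\theta'$, and once to $B_2$ and $-q$ with $t=\theta$.
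By concavity, $B:=\theta\widetilde B_1+\theta'\widetilde B_2\in\Gamma_k$ satisfies $\sigma_k(B)\ge s^k$.

Fix $\xi$ and $\tau_0$.
Let $p_1,p_2$ be the numbers which Lemma~\ref{shear} assigns to the vector $\xi+\tau_0e$, and put $p:=|p_1|+|p_2|$ and
\[
\tau:=\tau_0+\theta\theta'(p_1+p_2),\qquad\kappa:=\ell+q_e\tau_0+\theta'p_1-\theta p_2 .
\]
Then $B[\xi+\tau_0e]$ is at most the left-hand side of \eqref{H} plus
\[
\theta\theta'\Bigl(C\delta(\xi_e^2+\tau_0^2+\ell^2)-\frac{p^2}{32\eta}\Bigr).
\]
The last bracket in \eqref{H} equals $-\ell^2/4$ when $\kappa=\ell$.
Hence the right-hand side of \eqref{H} is at most
\[
A[\xi]+a\tau_0^2+2\tau_0\,\nu\cdot\xi-\tfrac14\theta\theta'\ell^2
+C\theta\theta'(p+\delta|\tau_0|)(p+|\tau_0|+|\xi_e|+|\ell|).
\]
For small $\delta$, Young's inequality eliminates $p$ and gives
\[
B[\xi+\tau_0e]\le A_1[\xi]+(a+C\delta)\tau_0^2+2\tau_0\,\nu\cdot\xi,\qquad
A_1:=A+\theta\theta'\bigl(C_2\delta\,e\otimes e-\tfrac18q\otimes q\bigr).
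\]
By Lemma~\ref{gain}, $A_1\in\Gamma_k$ and $\sigma_k(A_1)\ge(a^{-2}-C\delta)s^k$.

To return to $A$, take $\kappa=0$ and $\tau=-2\xi_e$ in \eqref{H}.
With the reflection $R:=I-2e\otimes e$, this gives
\[
R(\theta B_1+\theta'B_2)R\le A_2:=A-(1-a)\,e\otimes e+\frac2{1-a}\,q\otimes q .
\]
Thus $A_2\in\Gamma_k$.
For $m:=C_2\delta\theta\theta'/(1-a)$ and small $\delta$ we have $A_1+mA_2\le(1+m)A$.
Hence $A\in\Gamma_k$ and $(1+m)^k\sigma_k(A)\ge\sigma_k(A_1)$.
\end{proof}

\subsection{The three-point maximum principle}

Gradient bounds for bounded densities are known \cite{He,LMZ}.
We include a short proof of the form we need, by a two-point argument as in \cite[Lemma~3.2]{He}.

\begin{lemma}\label{lip}
If $u\in C^2(B_r)\cap C(\overline B_r)$ is $k$-admissible and $\sigma_k(D^2u)\le\Lambda$, then
\[
|Du(0)|\le36n\bigl(r^{-1}\osc_{B_r}u+\Lambda^{1/k}r\bigr).
\]
\end{lemma}

\begin{proof}
After scaling, $r=1$, $\osc u\le1$, and $\Lambda\le1$.
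It suffices to show that
\[
u(y)-u(x)-36n(d-d^2/8)-4|x|^2\le0,\qquad d:=|y-x|.
\]
At a positive maximum we would have $|x|<1/2$ and $0<d<1/4$.
Put $e:=(y-x)/d$, $A:=D^2u(x)$, and $B:=D^2u(y)$.
The second variation gives $B[\xi+\tau e]\le A[\xi]+8|\xi|^2-9n\tau^2$, and in particular $B[e]\le-9n$.
Averaging the choices $\tau=0$ and $\tau=-2\xi_e$, with $R:=I-2e\otimes e$, we get
\[
B_0:=\tfrac12(B+RBR)\le A+8I-18n\,e\otimes e .
\]
For $0\le t\le1$, $e$ is an eigenvector of $B_t:=B_0+9t(n\,e\otimes e-I)$ with nonpositive eigenvalue.
As long as $B_t\in\Gamma_k$, this implies $\sigma_{k-1}(B_t)\le T(B_t)[e]$, so $\sigma_k(B_t)$ is nondecreasing.
Thus $B_1\in\Gamma_k$.
Since $A\ge B_1+I$, we get $\sigma_k(A)>1$, a contradiction.
\end{proof}

We also use the following part of \cite[Lemma~3.1]{Lyu2}.

\begin{lemma}\label{second}
Let $0<\alpha<1$, and let $v\in C^2(B_1)$ be subharmonic.
If $v(x+h)+v(x-h)-2v(x)\le K|h|^{1+\alpha}$ whenever $|x|<3/4$ and $|h|\le1/16$, then $[Dv]_{C^\alpha(B_{1/2})}\le C(n,\alpha)K$.
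\end{lemma}

Let $u\in C^2(D)$ be a $k$-admissible solution of \eqref{eq} in an open set $D$.
Let $w\in C^2(D)$ be $k$-convex, and put $\varrho:=w-u$.
Assume that $|Du|$, $|Dw|$, $\varrho$, and $\diam D$ are at most $L$.
Fix $0<\alpha\le\alpha_*$ and $\gamma:=(1-\alpha)/8$.
For points $y,z$ and $0<\theta<1$, write
\[
\theta':=1-\theta,\qquad x:=\theta y+\theta'z,\qquad d:=|y-z|.
\]
On the open set $\mathcal S$ of triples $(y,z,\theta)$ with $[z,y]\subset D$ and $\varrho(x)>0$, define
\begin{equation}\label{Z}
Z:=\theta u(y)+\theta'u(z)-u(x)-\theta\theta'\Phi(x,d),\qquad
\Phi(x,d):=K\,\frac{d^{1+\alpha}\exp(-d^\gamma)}{\varrho(x)^2}.
\end{equation}
The terms involving $u$ sum to at most $2L\theta\theta'd$.
Hence
\begin{equation}\label{small}
Z>0\quad\Longrightarrow\quad d>0,\quad\Phi\le2Ld,\quad Kd^\alpha\le C\varrho(x)^2 .
\end{equation}

\begin{proposition}\label{three}
If $K\ge K_0(n,\lambda,\Lambda,\alpha,L)$, then $Z$ has no positive local maximum in $\mathcal S$.
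\end{proposition}

\begin{proof}
Suppose that $(y,z,\theta)$ is such a point.
Constants below are independent of $K\ge1$.
By \eqref{small}, $d$ is as small as we wish when $K$ is large.

\smallskip\noindent\emph{Step 1. The second variation.}
Put
\[
e:=\frac{y-z}d,\quad a:=\alpha-\gamma d^\gamma,\quad M:=\frac{2\Phi}{d^2},\quad
q:=\frac{2d\,D\varrho(x)}{\varrho(x)},\quad\epsilon:=\frac{2\theta\theta'\Phi}{\varrho(x)} .
\]
We may assume $a\in J:=[\alpha/2,\alpha]$.
Direct differentiation gives
\begin{equation}\label{Phi}
\begin{gathered}
\Phi_d=\tfrac{1+a}2Md,\qquad\Phi_{dd}=\tfrac M2\bigl(a(1+a)-\gamma^2d^\gamma\bigr)\le aM,\qquad\Phi_x=-\tfrac12Md\,q,\\
\Phi_{xd}=-\tfrac{1+a}2Mq,\qquad\Phi_{xx}=\tfrac34M\,q\otimes q-\tfrac{2\Phi}\varrho D^2\varrho .
\end{gathered}
\end{equation}
Use $x$, $h:=y-z$, and $\theta$ as coordinates, so that $y=x+\theta'h$ and $z=x-\theta h$.
The first variation in $h$ gives
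\begin{equation}\label{first}
Du(y)-Du(z)=\Phi_d\,e .
\end{equation}
Now differentiate twice in the direction $(\xi,\kappa e,\vartheta)$, where $\vartheta:=-\tau/d$.
The terms involving $u$ contribute
\begin{multline*}
\theta D^2u(y)[\xi+(\tau+\theta'\kappa)e]+\theta'D^2u(z)[\xi+(\tau-\theta\kappa)e]-D^2u(x)[\xi]\\
+2\vartheta\bigl(Du(y)-Du(z)\bigr)\cdot\bigl(\xi+(\tau+(1-2\theta)\kappa)e\bigr).
\end{multline*}
By maximality, this is at most the contribution of $\theta\theta'\Phi$, which is
\[
-2\vartheta^2\Phi+2\vartheta(1-2\theta)(\Phi_x\cdot\xi+\Phi_d\kappa)
+\theta\theta'\bigl(\Phi_{dd}\kappa^2+2\kappa\,\Phi_{xd}\cdot\xi+\Phi_{xx}[\xi]\bigr).
\]
By \eqref{first}, the terms containing $\vartheta\kappa$ cancel.
Substituting \eqref{Phi} and dividing by $M$, we obtain \eqref{H} with
\[
MB_1=D^2u(y),\qquad MB_2=D^2u(z),\qquad MA=(1+\epsilon)D^2u(x)-\epsilon D^2w(x).
\]

\smallskip\noindent\emph{Step 2. The contradiction.}
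By \eqref{small}, $\varrho(x)\ge d^{1/2}/C$ and $|q|+\epsilon\le Cd/\varrho(x)\le Cd^{1/2}$.
Also $s:=\lambda^{1/k}/M\le Cd^{1-\alpha}$.
Thus Proposition~\ref{matrix} applies with $\delta=Cd^{2\gamma}$.
Since $D^2w\in\overline\Gamma_k$,
\[
(1+\epsilon)^k\Lambda\ge\sigma_k\bigl(MA+\epsilon D^2w(x)\bigr)\ge M^k\sigma_k(A)\ge(a^{-2}-Cd^{2\gamma})\lambda .
\]
But $a^{-2}\ge\alpha^{-2}+2\gamma d^\gamma$ and $\alpha^{-2}\lambda\ge\Lambda$.
Hence $d^\gamma\le Cd^{2\gamma}$, which fails for small $d$.
\end{proof}

\begin{proof}[Proof of the H\"older estimate in Theorem~\ref{thm1}]
Put $r:=\dist(\Omega',\partial\Omega)/4$, and let $D$ be the $2r$-neighborhood of $\Omega'$.
By Lemma~\ref{lip}, $|Du|\le L_0$ on the $3r$-neighborhood.
Let $\widetilde w:=\max\{u,w\}$ in $\Omega'$ and $\widetilde w:=u$ elsewhere.
This function is $k$-convex in $\Omega$, and $|\widetilde w|\le\|u\|_\infty$ by the maximum principle.

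Mollify $\widetilde w$ with a nonnegative radial kernel at scale $t:=\min\{r,\delta/(4L_0)\}$, subtract $L_0t$, and call the result $w$ again, keeping $U$ unchanged.
The new $w$ is smooth and $k$-convex \cite[Lemma~2.3]{TW2}, and $|Dw|\le C$.
We have $\varrho\le0$ on $\partial D$, and $\varrho\ge3\delta/4$ on $U$ by subharmonicity.

Take $\alpha=\alpha_*$ and $K$ large.
Where $Z>0$, \eqref{small} gives
\[
d\le\frac{\varrho(x)}{4L}\le\frac12\dist(x,\partial D).
\]
Where $Z\ge c>0$, the quantities $\theta\theta'$, $d$, and hence $\varrho(x)$ are bounded below.
So $\{Z\ge c\}$ is compact in $\mathcal S$, and Proposition~\ref{three} implies $Z\le0$.

There is a controlled $r_1>0$ such that $B_{2r_1}(x_0)\subset D\cap\{\varrho\ge\delta/2\}$ for $x_0\in U$.
Taking $\theta=1/2$ and applying Lemma~\ref{second}, we obtain
\begin{equation}\label{local}
[Du]_{C^{\alpha_*}(B_{r_1}(x_0))}\le C\qquad(x_0\in U).
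\end{equation}
The gradient bound handles pairs of points at larger distance.
\end{proof}

\section{From \texorpdfstring{$C^{1,\alpha}$}{C1,alpha} bounds to Sobolev estimates}

In this section $g:=\Delta u$, so that $|D^2u|\le g$.
We write $u_t(x)$ and $g_t(x)$ for averages over $B_t(x)$, with $u_0:=u$.
Integration by parts gives
\begin{equation}\label{avg}
\partial_tu_t(x)=\frac t{2|B_1|}\int_{B_1}(1-|y|^2)\,g(x+ty)\,dy,\qquad\text{so}\quad0\le\partial_tu_t\le\frac t2g_t .
\end{equation}

\subsection{Higher integrability for all \texorpdfstring{$k$}{k}}

An envelope of averages and inequality \eqref{trace} below were used by Lyu \cite[Section~2]{LyuK} to prove $W^{2,1}$ regularity.
We linearize at $u$ rather than at the envelope, and we use the H\"older bound to control the cutoff error.

\begin{proposition}\label{sob}
Let $u\in C^4(B_4)$ be a $k$-admissible solution of \eqref{eq} with $[Du]_{C^\alpha(B_4)}\le1$, where $0<\alpha\le\alpha_*$.
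If $0<\varepsilon\le c_n\alpha$, then
\[
\int_{B_1}g^{1+\varepsilon}\,dx\le C(n)\,(1+\lambda^{-1})^{\varepsilon/(2\alpha)} .
\]
\end{proposition}

\begin{proof}
Constants depend only on $n$.
After subtracting an affine function, $|u|\le C$.
The matrix $T:=T(D^2u)$ is divergence free, and the same holds with any $j\le k$ in place of $k$.
Hence $\int\chi\,\sigma_j(D^2u)\le C\int|D^2\chi|\,\sigma_{j-1}(D^2u)$ for test functions $\chi$, and by induction
\begin{equation}\label{mass}
\int_{B_3}(g+\tr T)\,dx\le C .
\end{equation}
Fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$, and put $d\mu:=\chi\,dx$.
For $P\ge20$ define on $B_3$
\[
Y:=\max_{0\le t\le1}\bigl(u_t-u-Pt^2/4\bigr),\qquad E:=\{Y>0\}.
\]
Since $u_t-u\le t^{1+\alpha}$, the expression in parentheses is positive only if $t<(4/P)^{1/(1-\alpha)}\le4/P$.
In particular $0\le Y\le CP^{-1-2\alpha}$.

\smallskip\noindent\emph{Step 1. An upper bound for $\mu(E)$.}
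For $A,B\in\Gamma_k$, the quotient $\sigma_k/\sigma_1$ is nondecreasing along $A+tB$.
Differentiating at $t=0$ gives
\begin{equation}\label{trace}
T(A):B\ge\sigma_k(A)\frac{\tr B}{\tr A}.
\end{equation}
The function $Y$ is locally semiconvex.
Let $x\in E$ be a point of twice differentiability, and let $t\in(0,1)$ be a maximizer at $x$.
Then $D^2Y\ge D^2u_t-D^2u$ and $\partial_tu_t=Pt/2$ at $x$.
By \eqref{avg}, $\tr D^2u_t=g_t\ge P$.
Since $D^2u_t\in\Gamma_k$, \eqref{trace} yields $T:D^2Y\ge f(P/g-k)$ at $x$.

The singular part of $D^2Y$ is nonnegative, and $D^2Y\ge0$ almost everywhere on $\{Y=0\}$.
Integrating by parts twice and using \eqref{mass}, we get
\[
\int_Ef\Bigl(\frac Pg-k\Bigr)d\mu\le\int Y\,T:D^2\chi\,dx\le CP^{-1-2\alpha}.
\]
The integrand is at least $k\lambda/\alpha$ where $g\le\alpha P/(2k)$.
It is nonnegative where $g\le P/k$, and it is at least $-k\Lambda\ge-k\lambda/\alpha^2$ everywhere.
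Therefore
\begin{equation}\label{upperE}
\mu(E)\le\mu\{g>\alpha P/(2k)\}+\alpha^{-1}\mu\{g>P/k\}+C\lambda^{-1}P^{-1-2\alpha}.
\end{equation}

\smallskip\noindent\emph{Step 2. A lower bound for $\mu(E)$.}
Let $N:=5\cdot8^n$.
Suppose that $x\in B_2$, $0<t\le1/8$, and $g_t(x)\ge NP$.
For $y\in B_t(x)$ and $4t\le s\le8t$ we have $B_t(x)\subset B_{s/2}(y)$, so \eqref{avg} gives $\partial_su_s(y)\ge8^{-n}tg_t(x)\ge5Pt$.
Hence $u_{8t}(y)-u(y)>P(8t)^2/4$.
It follows that $B_t(x)\subset E$ and $t<1/(2P)\le1/40$.

For each $x\in B_2$ with $g(x)>NP$, take the largest such $t$.
Then $g_{5t}(x)<NP$.
By Vitali's lemma, there are disjoint balls $B^j$ of this family whose fivefold dilates cover $B_2\cap\{g>NP\}$.
We have $\sum|B^j|\le C/P$ by \eqref{mass}, and $\osc_{5B^j}\chi\le C/P$.
Thus
\begin{equation}\label{lowerE}
\int_{\{g>NP\}}g\,d\mu\le CP\sum_j\Bigl(\mu(B^j)+\frac{|B^j|}P\Bigr)\le CP\mu(E)+\frac CP .
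\end{equation}

\smallskip\noindent\emph{Step 3. Integration in $P$.}
Insert \eqref{upperE} in \eqref{lowerE}, multiply by $\varepsilon P^{\varepsilon-1}$, and integrate over $P\ge P_0:=20(1+\lambda^{-1})^{1/(2\alpha)}$.
Since $\varepsilon\le\alpha/2$, Tonelli's theorem and \eqref{mass} give
\[
\int g^{1+\varepsilon}\,d\mu\le C\varepsilon\alpha^{-1-\varepsilon}\int g^{1+\varepsilon}\,d\mu+CP_0^\varepsilon .
\]
As $\alpha^{-\varepsilon}\le\alpha^{-\alpha}\le2$, the first term on the right is absorbed when $c_n$ is small.
\end{proof}

\begin{proof}[Proof of the Sobolev estimate in Theorem~\ref{thm1}]
By \eqref{local}, Proposition~\ref{sob} applies with $\alpha=\alpha_*$ to a fixed multiple of $u(x_0+r_1x/4)$, for each $x_0\in U$.
A controlled number of the balls $B_{r_1/4}(x_0)$ cover $U$.
\end{proof}

\subsection{The optimal exponent for \texorpdfstring{$k=2$}{k=2}}

We replace the envelope by the solution of the obstacle problem for the Laplacian, which makes the covering argument unnecessary.
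The algebraic inequality \eqref{pointwise} is a form of the one used for the integral comparison in \cite{CZZ,Lyu2}.
Step~3 follows the argument of \cite[Section~2]{LYYZ}.

\begin{proof}[Proof of Theorem~\ref{thm2}]
We use the following result of Lyu \cite[Step~4 in the proof of Theorem~A.1]{Lyu2}, which rests on the Hessian estimate of Li-Wu \cite{LiWu}.
There is a $2$-admissible $w\in C^\infty(B_{3/2})\cap C(\overline B_{3/2})$ with $w=u$ on $\partial B_{3/2}$ and $w-u\ge2\delta$ on $B_{5/4}$, where $\delta>0$ depends only on $n,\lambda,\Lambda,\|u\|_\infty$.
Write $\alpha=\alpha_*$ and $\varepsilon=c_n\alpha$.
Theorem~\ref{thm1} gives
\begin{equation}\label{known}
\|u\|_{C^{1,\alpha}(B_{5/4})}+\|g\|_{L^{1+\varepsilon}(B_{5/4})}\le C .
\end{equation}
Let $P\ge P_0$, where $P_0$ is a large controlled constant.

\smallskip\noindent\emph{Step 1. The obstacle problem.}
Let $D:=B_{6/5}$.
By the classical theory \cite[Chapter~1]{Friedman}, there is $Y\in C^1(\overline D)\cap W^{2,2}(D)\cap C^{1,1}_{\rm loc}(D)$ such that $Y\ge0$, $Y=0$ on $\partial D$, and $v:=u+Y$ satisfies
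\[
\Delta v\le P\quad\text{in }D,\qquad\Delta v=P\quad\text{in }E:=\{Y>0\}.
\]
Almost everywhere outside $E$ we have $D^2Y=0$, and hence $g=\Delta v\le P$.

By \eqref{known} and the divergence theorem, $\Delta u_t\le C_1t^{\alpha-1}$ and $0\le u_t-u\le Ct^{1+\alpha}$ in $D$ for small $t$.
Choose $t$ with $C_1t^{\alpha-1}=P$.
The maximum principle in $E$ gives $v\le u_t$, so
\begin{equation}\label{Ysup}
0\le Y\le CP^{-p_*}.
\end{equation}
Next, $\int_E(P-g)=\int_D\Delta Y\le0$.
H\"older's inequality and \eqref{known} then give $P|E|\le\int_Eg\le CP^{-\varepsilon}$.
Consequently $\int_D(\Delta v)^2\le P^2|E|+P^{1-\varepsilon}\int_Dg^{1+\varepsilon}\le CP^{1-\varepsilon}$.
Using the interior $W^{2,2}$ estimate for $v$ and $|D^2Y|\le|D^2v|+g$, we obtain
\begin{equation}\label{err}
\int_{E\cap B_{9/8}}\Bigl(|D^2Y|+\frac{P^2+|D^2v|^2}P\Bigr)dx\le CP^{-\varepsilon}.
\end{equation}

\smallskip\noindent\emph{Step 2. Two integral inequalities.}
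Let $\chi:=\eta^2$, where $\eta\in C_c^\infty(B_{9/8})$ equals one on $B_1$, and put $d\mu:=\chi\,dx$.
We claim that
\begin{equation}\label{two}
\int_E\Bigl(\frac gP-1\Bigr)d\mu\le CP^{-p_*-\varepsilon},\qquad
\int_Ef\Bigl(\frac Pg-1\Bigr)d\mu\le CP^{-p_*-\varepsilon}.
\end{equation}
The first integral equals $-P^{-1}\int Y\Delta\chi$, so its bound follows from \eqref{Ysup}.

In $E$ put $F:=\sigma_2(D^2v)=\frac12(P^2-|D^2v|^2)$.
We have
\[
D^2u:D^2v\le\frac P{2g}|D^2u|^2+\frac g{2P}|D^2v|^2=Pg-\frac Pgf-\frac gPF
\]
and $-\sigma_2(D^2Y)=Pg-D^2u:D^2v-f-F$.
Hence
\begin{equation}\label{pointwise}
f\Bigl(\frac Pg-1\Bigr)\le-\sigma_2(D^2Y)+\frac FP\Delta Y\quad\text{in }E.
\end{equation}
By approximation in $W^{2,2}$, we have $2\int\chi\,\sigma_2(D^2Y)=\int Y\,T(D^2Y):D^2\chi$.
This is $O(P^{-p_*-\varepsilon})$ by \eqref{Ysup} and \eqref{err}.

For the last term in \eqref{pointwise}, note that the entries of $D^2v$ are harmonic in $E$.
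Thus $\Delta F=-|D^3v|^2$ and $|DF|\le|D^2v||D^3v|$.
Since $\chi=\eta^2$, Young's inequality gives
\[
\Delta(\chi F)\le C(P^2+|D^2v|^2)\mathbf 1_{B_{9/8}}\quad\text{in }E .
\]
Choose a smooth $\phi$ on $[0,\infty)$ with $0\le\phi(t)\le t$, $\phi=0$ on $[0,1]$, and $\phi(t)=t$ for $t\ge2$.
The function $Y_h:=h\phi(Y/h)$ has compact support in $E$, so
\[
\frac1P\int_E\chi F\,\Delta Y_h=\frac1P\int_EY_h\,\Delta(\chi F)\le CP^{-p_*-\varepsilon}.
\]
Because $Y\ge0$ is locally $C^{1,1}$, both $|DY|^2/Y$ and $F$ are bounded on $E\cap B_{9/8}$, though not by controlled constants.
Hence $\Delta Y_h\to\Delta Y$ boundedly there as $h\to0$.
Dominated convergence completes the proof of \eqref{two}.

\smallskip\noindent\emph{Step 3. The distribution function.}
Put $m:=\sqrt{\lambda\Lambda}$, $G:=mg/f$, and $X:=\max\{g,G\}$.
Then $\min\{g,G\}\ge\alpha X$.
Multiply the first inequality in \eqref{two} by $m$ and add the second.
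This gives
\[
\int_E(g-P)(G-P)\frac{d\mu}G\le CP^{1-p_*-\varepsilon}.
\]
The integrand is nonnegative where $X\le P$.
It is nonpositive almost everywhere on $\{X>P\}\setminus E$, where $g\le P<G$.
So the inequality remains true with $\{X>P\}$ in place of $E$.
On that set,
\[
(g-P)(G-P)\ge(X-P)(\alpha X-P)=\alpha(X-P)^2-(1-\alpha)P(X-P).
\]
Thus $\mathcal I(P):=\int(X-P)_+^2\,G^{-1}d\mu$ satisfies $\alpha\mathcal I+\frac{1-\alpha}2P\mathcal I'\le CP^{1-p_*-\varepsilon}$.
Since $p_*-1=2\alpha/(1-\alpha)$, this reads
\[
\bigl(P^{p_*-1}\mathcal I\bigr)'\le CP^{-1-\varepsilon}.
\]
As $\mathcal I(P_0)\le C\int g\,d\mu\le C$, we conclude that $\mathcal I(P)\le CP^{1-p_*}$.
Finally, $(X-P)^2/G\ge X/4\ge P/2$ where $g>2P$.
Hence $\mu\{g>2P\}\le CP^{-p_*}$.
\end{proof}

\section{Global estimates}

We work under the hypotheses of Theorem~\ref{thm3}, and constants depend on the data listed there.
Put $\alpha_0:=\min\{\beta/2,1/(2k+2)\}$ and $d_x:=\dist(x,\partial\Omega)$.

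For large $N$, the function $-d_x+Nd_x^2$ is $k$-admissible in a closed boundary collar.
As in \cite{CNS} and \cite[Section~2.1]{Lyu2}, extend it inward by a regularized maximum with a strictly convex quadratic, and multiply by a large constant.
This gives $\psi\in C^{2,\beta}(\overline\Omega)$ with
\[
\psi<0\ \text{ in }\Omega,\qquad\psi=0,\ D\psi\ne0\ \text{ on }\partial\Omega,\qquad D^2\psi-2I\in\Gamma_k\ \text{ on }\overline\Omega,
\]
and $\psi$ is a function of $d_x$ near $\partial\Omega$.
Extend $\psi$ and $\varphi$ to $C^{2,\beta}(\mathbb R^n)$, and put
\[
s:=-\psi,\qquad v:=\frac{u-\varphi}s\in C(\overline\Omega).
\]
Comparison with $\varphi\pm C\psi$ gives $|v|\le C$.
Lemma~\ref{lip} on $B_{d_x}(x)$ then gives $|Du|\le C$.
For $z\in\partial\Omega$ and small $\tau\ge0$, let $z_\tau$ be the point of the inner normal at $z$ where $s=\tau$.

\subsection{Boundary estimates}

The following proof uses only barriers and the upper bound on $f$.
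The last term of the barrier in Step~1 is modeled on the boundary layer in \cite[Section~2.2]{Lyu2}.

\begin{proposition}\label{bdry}
We have $|Du(x)-Du(z)|\le C|x-z|^{\alpha_0}$ for all $x\in\overline\Omega$ and $z\in\partial\Omega$.
\end{proposition}

\begin{proof}
\emph{Step 1. Tangential oscillation.}
We show that for small $r$,
\begin{equation}\label{tang}
|v(z'_\tau)-v(z_\tau)|\le Cr^{2\alpha_0}\qquad(z,z'\in\partial\Omega,\ |z-z'|\le r,\ 0\le\tau\le r).
\end{equation}
Let $R$ be a rigid motion, within $Cr$ of the identity, which maps $z$ and its inner normal to $z'$ and its inner normal.
Then $Rz_\tau=z'_\tau$.
Let $\ell$ be the affine Taylor polynomial of $\varphi\circ R-\varphi$ at $z$.
The function $\psi\circ R-\psi$ vanishes at $z$ together with its gradient, and both differences have Hessian $O(r^\beta)$.
Hence
\[
|\psi\circ R-\psi|+|\varphi\circ R-\varphi-\ell|\le Cr^\beta|x-z|^2\quad\text{on }\overline\Omega .
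\]
Put $G:=u\circ R-u-\ell$ on $\Omega_R:=\Omega\cap R^{-1}\Omega$.
The gradient bound gives $G\le Cr$.
On $\partial\Omega_R$ one of $\psi$, $\psi\circ R$ vanishes, so $|v|\le C$ gives $G\le Cr^\beta|x-z|^2$ there.

Let $t:=r^{k/(k+1)}$.
On $D:=\Omega_R\cap\{s<t\}$ consider
\[
V:=r^\beta\bigl(\psi-|x-z|^2\bigr)+\frac rt\psi+t^{1/k}\Bigl(2\psi+\frac{\psi^2}{2t}\Bigr).
\]
All three terms are nonpositive and $k$-admissible.
The Hessian of the last is at least $t^{1/k}(D^2\psi+t^{-1}D\psi\otimes D\psi)$, so $\sigma_k(D^2V)\ge c>0$ by \eqref{rankone}.
For a large constant $A$ we therefore have $G+AV\le0$ on $\partial D$ and $\sigma_k(D^2(u\circ R+AV))>\Lambda$ in $D$.
By comparison, $G\le-AV$ in $D$.
Evaluating at $z_\tau$ and dividing by $\tau$ gives $v(z'_\tau)-v(z_\tau)\le C(r^\beta+r^{1/(k+1)})$.
Exchanging $z$ and $z'$ proves \eqref{tang}.

\smallskip\noindent\emph{Step 2. The largest possible slope.}
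Fix $z\in\partial\Omega$, with tangent hyperplane $\Pi_z$.
Let $v^*$ be the supremum of those $c$ for which $(D^2\varphi-cD^2\psi)(z)|_{\Pi_z}\in\Gamma_{k-1}$, and put $H^*:=D^2\varphi-v^*D^2\psi$.
Then $|v^*|\le C$ and $H^*(z)|_{\Pi_z}\in\partial\Gamma_{k-1}$.
If a hyperplane $\Pi$ makes an angle $O(|x-z|)$ with $\Pi_z$, then
\begin{equation}\label{close}
\text{the eigenvalues of }H^*(x)|_\Pi\text{ and }H^*(z)|_{\Pi_z}\text{ differ by }O(|x-z|^\beta).
\end{equation}
Let $\omega:=s+|x-z|^2/2$ and $W:=\varphi+v^*s+A\omega^{1+\alpha_0}$.
If $u-W$ had a maximum at $x\in\Omega$, then $D^2W(x)\in\Gamma_k$.
Restrict this matrix to a hyperplane $\Pi$ orthogonal to $D\omega(x)$.
Since $D^2\omega=-I-(D^2\psi-2I)$, we get
\[
H^*(x)|_\Pi-A\,\omega(x)^{\alpha_0}I\in\Gamma_{k-1}.
\]
We have $|D\omega(x)-Ds(z)|\le C|x-z|$ and $|x-z|^\beta\le C\omega(x)^{\alpha_0}$.
For large $A$, \eqref{close} therefore gives $H^*(z)|_{\Pi_z}\in\Gamma_{k-1}$, a contradiction.
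As $u\le W$ on $\partial\Omega$, we conclude that $u\le W$ in $\Omega$.
In particular,
\begin{equation}\label{vstar}
v(z_t)\le v^*+Ct^{\alpha_0}\quad\text{for small }t.
\end{equation}

\smallskip\noindent\emph{Step 3. Normal oscillation.}
We show that for small $t$,
\begin{equation}\label{normal}
|v(z_t)-v(z_\tau)|\le Ct^{\alpha_0}\qquad(z\in\partial\Omega,\ 0\le\tau\le t).
\end{equation}
Let $m\ge0$ be the supremum of $v(z_t)-v(z_\tau)$ over these $z$ and $\tau$.
Fix $z$, and put $b:=v(z_t)$ and $D:=\{x\in\Omega:s<t,\ |x-z|^2<8t\}$.
By \eqref{tang} with $r=C\sqrt t$,
\begin{equation}\label{top}
|v-b|\le C_1t^{\alpha_0}\ \text{ on }\overline D\cap\{s=t\},\qquad v\ge b-C_1t^{\alpha_0}-m\ \text{ on }\overline D .
\end{equation}
For a large constant $A$, the function
\[
\varphi+(b+C_1t^{\alpha_0})s+A|x-z|^2+A's(t-s)
\]
dominates $u$ on $\partial D$.
It is superharmonic for a large constant $A'$, because $\Delta(s(t-s))=-2|Ds|^2+O(t)$.
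Hence $v(z_\tau)\le b+Ct^{\alpha_0}$.

For the opposite inequality put $\epsilon:=m/4+C_2t^{\alpha_0}$, with $C_2\ge C_1$ large, and
\[
\underline W:=\varphi+(b-3\epsilon)s+\frac\epsilon{2t}s^2-\frac\epsilon2|x-z|^2 .
\]
On $\overline D$ we have $\underline W\le\varphi+(b-2\epsilon)s$.
Where $|x-z|^2=8t$, we have $\underline W\le\varphi+(b-2\epsilon-m)s$.
Thus $\underline W\le u$ on $\partial D$ by \eqref{top}.
Moreover,
\[
D^2\underline W=H+\frac\epsilon tD\psi\otimes D\psi,\qquad
H:=H^*+\Bigl(v^*-b+3\epsilon-\frac{\epsilon s}t\Bigr)D^2\psi-\epsilon I .
\]
By \eqref{vstar}, the coefficient of $D^2\psi$ is at least $\epsilon$, so $H-H^*-\epsilon I\in\Gamma_k$.
Let $\Pi:=D\psi(x)^\perp$.
For large $C_2$, \eqref{close} gives $H|_\Pi-\frac\epsilon2I\in\Gamma_{k-1}$ in $D$.
Since $|H|\le C$ and $k\alpha_0<1$, \eqref{rankone} yields, for $1\le j\le k$ and small $t$,
\[
\sigma_j(D^2\underline W)=\sigma_j(H)+\frac\epsilon t|D\psi|^2\sigma_{j-1}(H|_\Pi)\ge c\,t^{k\alpha_0-1}-C>\Lambda .
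\]
By comparison, $\underline W\le u$ in $D$, and so $b-v(z_\tau)\le3\epsilon+Ct$.
Taking the supremum gives $m\le\frac34m+Ct^{\alpha_0}$, which proves \eqref{normal}.

\smallskip\noindent\emph{Step 4. The gradient.}
By \eqref{tang} and \eqref{normal}, $|v(x)-v(z)|\le C|x-z|^{\alpha_0}$ for $x\in\overline\Omega$ and $z\in\partial\Omega$.
Hence $Du=D\varphi+vDs$ is bounded in $C^{\alpha_0}(\partial\Omega)$.
Also $|u(x)-\ell_z(x)|\le C|x-z|^{1+\alpha_0}$, where $\ell_z$ is the affine Taylor polynomial of $u$ at $z$.
If $z$ is a nearest boundary point to $x$, Lemma~\ref{lip} for $u-\ell_z$ on $B_{d_x}(x)$ gives $|Du(x)-Du(z)|\le Cd_x^{\alpha_0}$.
The triangle inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm3}}

\noindent\emph{Step 1. The H\"older estimate.}
In \eqref{Z} take $D=\Omega$ and $w=u+1$, so that $\varrho=1$.
Then $Z$ is continuous on the compact set of triples with $[z,y]\subset\overline\Omega$ and $0\le\theta\le1$.
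If $[z,y]$ meets $\partial\Omega$, Proposition~\ref{bdry} bounds the oscillation of $Du$ on this segment by $Cd^{\alpha_0}$.
Then $\theta u(y)+\theta'u(z)-u(x)\le C\theta\theta'd^{1+\alpha_0}$, so $Z\le0$ at such triples for large $K$.
By Proposition~\ref{three}, $Z\le0$ everywhere.

Lemma~\ref{second}, after scaling, gives $|Du(x)-Du(y)|\le C|x-y|^\alpha$ when $|x-y|<d_x/2$.
Otherwise a nearest boundary point $z$ to $x$ satisfies $|x-z|+|y-z|\le5|x-y|$, and Proposition~\ref{bdry} gives the same bound.
Thus $[Du]_{C^\alpha(\overline\Omega)}\le C_0$.

\smallskip\noindent\emph{Step 2. The Sobolev estimate.}
For $x_0\in\Omega$ and $r:=d_{x_0}/5$, apply Proposition~\ref{sob} to $u(x_0+rx)/(C_0r^{1+\alpha})$.
Both density bounds are multiplied by $C_0^{-k}r^{k(1-\alpha)}$, so $\alpha_*$ is unchanged.
We obtain
\[
\int_{B_r(x_0)}(\Delta u)^{1+\varepsilon}\le Cr^{n-\kappa},\qquad
\kappa:=(1-\alpha)\Bigl(1+\varepsilon+\frac{k\varepsilon}{2\alpha}\Bigr).
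\]
Since $\varepsilon\le\alpha^2/n$, we have $\kappa\le1-\alpha^2$.
Summing over a Whitney covering gives $\int_\Omega(\Delta u)^{1+\varepsilon}\le C\int_\Omega d_x^{-\kappa}\,dx\le C$.\qed

\appendix
\section{Weak solutions and examples}

\begin{proof}[Proof of Corollary~\ref{cor}]
On a ball $B\Subset\Omega$, take smooth densities $f_j\in[\lambda,\Lambda]$ converging to $f$ in $L^1$, and smooth boundary values converging uniformly to $u$.
Let $u_j$ be the corresponding smooth admissible solutions \cite{CNS}.
The linearization of $\sigma_k^{1/k}$ has determinant bounded below on $\Gamma_k$ \cite{WangS}.
By concavity and the Alexandrov-Bakelman-Pucci estimate, $(u_j)$ converges uniformly.
The limit is $u$, by weak continuity and the comparison principle for Hessian measures \cite{TW1}.

Applying Theorem~\ref{thm2} to $u_j$ settles the case $k=2$.
In general, Theorem~\ref{thm1} gives the stated regularity near $x_0$ whenever there are a ball $B'\Subset\Omega$ containing $x_0$ and a $k$-convex $w$ with $w<u$ on $\partial B'$ and $w(x_0)>u(x_0)$.
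Such points form an open set, and we show that it has full measure.

By \cite[Lemma~2.2 and its proof]{LyuK}, for almost every $x_0$ there are affine functions $\ell_r$ and a quadratic $Q$ with $D^2Q\in\Gamma_k$ such that
\[
u^r:=r^{-2}u(x_0+r\,\cdot)-\ell_r\to Q\quad\text{in }L^1(B_1)\text{ as }r\to0.
\]
Lemma~\ref{lip} passes to weak solutions.
With $d:=1-|x|$, it gives $\sup d^{n+1}|Du^r|\le C(1+\sup d^n|u^r|)$.
For each $\eta>0$, averaging over small balls gives
\[
\sup d^n|u^r|\le\eta\sup d^{n+1}|Du^r|+C_\eta\|u^r\|_{L^1(B_1)}.
\]
Hence the functions $u^r$ are locally equi-Lipschitz, and they converge locally uniformly.
For small $\eta$ and then small $r$, the admissible function $Q+\eta(1/8-|x|^2)$ exceeds $u^r$ at $0$ and is less than $u^r$ on $\partial B_{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{ex}]
(i) By \cite[Theorem~1.2]{LYYZ}, after multiplication by a constant, there is a convex function $v$ on $\mathbb R^2$ with Monge-Amp\`ere density in $[\lambda,\Lambda]$ such that $v\notin W^{2,p_*}_{\rm loc}$ and $v$ is a positive multiple of $|x|^2$ outside a square.
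By mollification and weak continuity,
\[
u:=v(x_1,x_2)+\tfrac12(x_3^2+\dots+x_k^2)
\]
is a weak solution in $\mathbb R^n$.
It differs by a bounded function from a quadratic $Q$ with $D^2Q\in\Gamma_k$.
Take $w:=Q-\eta|x|^2+N$ with $\eta$ small and $N$ large, and let $\Omega'$ be a sufficiently large ball.

(ii) We use a high-dimensional version of Wang's example \cite{WangEx}.
Since $\sqrt2\alpha_*<1$, we can choose $a<\sqrt2\alpha_*$, close to it, with
\begin{equation}\label{ratio}
\frac{2(1+a)}{a^2(1+2a)}<\frac\Lambda\lambda .
\end{equation}
For $(x_1,y)\in\mathbb R\times\mathbb R^m$ and $r:=|y|$, put
\[
V:=\begin{cases}
|x_1|^{1+a}+\frac13r^2|x_1|^{1-a},&r\le|x_1|^a,\\[2pt]
\frac{2-a}3r^{1+1/a}+\frac{2+a}3x_1^2r^{1-1/a},&r>|x_1|^a .
\end{cases}
\]
The two expressions agree to first order on $r=|x_1|^a$.
Thus $V$ is $C^1$, and locally $C^{1,1}$ away from the origin.
Direct calculation shows that $V_{11}V_r/r$ has the ranges
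\[
\Bigl[\frac{4a(1+2a)}9,\frac{2a(1+a)}3\Bigr]\quad\text{and}\quad
\Bigl(\frac{4(2+a)}9,\frac{2(4-a^2)(1+a)}{9a}\Bigr]
\]
in the two regions.
Both lie in $[4a(1+2a)/9,\,8(1+a)/(9a)]$, and the ratio of these endpoints is the left-hand side of \eqref{ratio}.

With $t:=\max\{|x_1|,r^{1/a}\}$, homogeneity gives
\begin{equation}\label{hom}
V_{11}\asymp t^{a-1},\qquad|D_yV_1|\le C,\qquad|D_y^2V|\le Ct^{1-a}.
\end{equation}
As $t\to0$ we therefore have $\sigma_1(D^2V)\to\infty$, $\sigma_j(D^2V)\to0$ for $j\ge3$, and
\[
\sigma_2(D^2V)=(m-1)\frac{V_{11}V_r}r+\bigl(V_{11}V_{rr}-V_{1r}^2\bigr)+o(1).
\]
The middle term is bounded independently of $m$.

Let $u:=V+|z|^2/2$ with $z\in\mathbb R^{k-2}$, so that $n=m+k-1$.
As $t\to0$, $\sigma_j(D^2u)\to\infty$ for $1\le j<k$, and $\sigma_k(D^2u)=\sigma_2(D^2V)+o(1)$.
Fix $m$ large and multiply $u$ by a suitable constant.
By \eqref{ratio}, we then have $D^2u\in\Gamma_k$ and $\lambda\le\sigma_k(D^2u)\le\Lambda$ almost everywhere in a small ball $\Omega$ about the origin.

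The function $u$ lies in $W^{2,1}(\Omega)$.
Mollify it at scale $h$ in $x_1$ and $h^a$ in $y$.
The resulting functions are $k$-admissible, and the upper bounds in \eqref{hom} hold for them with $t+h$ in place of $t$.
So their densities are uniformly bounded and converge almost everywhere.
By weak continuity, $u$ is a weak solution.

Finally, $u(0)=0$ and $u>0$ elsewhere, so we may take a small positive constant for $w$.
On the $x_1$-axis $u$ is a multiple of $|x_1|^{1+a}$, which is not $C^{1,\sqrt2\alpha_*}$ near the origin.
\end{proof}

\end{document}
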